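\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Teich}{Teich}

\begin{document}

\title{Hyperbolic surfaces with first eigenvalue of large multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed orientable hyperbolic surfaces of arbitrarily large genus $g$ on which the first positive eigenvalue of the Laplacian has multiplicity at least $(4\sqrt2-o(1))\sqrt g$. This is four times the lower bound of Colbois and Colin de Verdi\`ere, and it exceeds the maximum $(2\sqrt3+o(1))\sqrt g$ predicted by Colin de Verdi\`ere's chromatic conjecture. The conjecture therefore fails in infinitely many genera, and fails asymptotically, already in constant curvature. The proof reduces the problem to linear algebra on a finite graph of groups.
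\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \textit{multiplicity} $m_1(X)$ of the first positive Laplace eigenvalue of a closed Riemannian surface $X$ is bounded in terms of the topology of $X$. This was discovered by Cheng \cite{Che}, and after work of Besson \cite{Bes} and others, S\'evennec \cite{Sev} proved that $m_1(X)\le 2g+3$ for every metric on the orientable surface of genus $g\geq2$. Letrouit--Machado \cite{LM} obtained a sublinear bound for negatively curved surfaces of bounded geometry.

A much smaller bound is suggested by the theory of graphs. If a complete graph on $k$ vertices embeds in a surface, then the surface carries a Schr\"odinger operator whose second eigenvalue has multiplicity $k-1$. Colin de Verdi\`ere \cite{CdV86,CdV87} conjectured that the largest possible value of $m_1$ is one less than the chromatic number of the surface. In genus $g$, this predicts that every metric satisfies
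\begin{gather}\label{eqn_conjecture}
m_1(X)\le\Big\lfloor\frac{5+\sqrt{48g+1}}2\Big\rfloor=(2\sqrt3+o(1))\sqrt g.
\end{gather}

The aim of this article is to decide whether \eqref{eqn_conjecture} holds in large genus. We work with hyperbolic metrics only. Let $m(g)$ denote the maximum of $m_1$ over closed connected orientable hyperbolic surfaces of genus $g$.

We first recall the known lower bounds. Burger--Colbois \cite{BC} obtained multiplicities of order $\sqrt g$ from isometry groups with large irreducible representations. Colbois--Colin de Verdi\`ere \cite{CC} pinched a surface onto a complete graph and proved that
\begin{gather}\label{eqn_CC}
m(g)\ge\Big\lfloor\frac{1+\sqrt{8g+1}}2\Big\rfloor=(\sqrt2+o(1))\sqrt g
\end{gather}
for $g\ge3$. More recently, Fortier Bourque, Gruda-Mediavilla, Petri and Pineault \cite{FGPP} found the first counterexamples to \eqref{eqn_conjecture}, among them hyperbolic surfaces of genus $10$ and $17$. Their proof applies a twisted trace formula to individual covers of triangle orbifolds. It leaves open whether \eqref{eqn_conjecture} has only finitely many exceptions, and whether it is correct to leading order. Our main result answers both questions in the negative.

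\begin{theorem}\label{thm_main}
We have
\begin{gather*}
\limsup_{g\to\infty}\frac{m(g)}{\sqrt g}\ge4\sqrt2.
\end{gather*}
\end{theorem}

\noindent Since $4\sqrt2/(2\sqrt3)=\sqrt{8/3}>1.63$, we obtain the following.

\begin{corollary}
For infinitely many $g$, there is a closed hyperbolic surface of genus $g$ for which $m_1$ is more than $1.63$ times the conjectured maximum \eqref{eqn_conjecture}.
\end{corollary}

The constant in Theorem \ref{thm_main} comes from a count of parameters. Making $m$ eigenvalues coincide imposes about $m^2/2$ conditions, and Teichm\"uller space has dimension about $6g$. Equating the two gives the constant in \eqref{eqn_conjecture}. A finite group $G$ of isometries changes both numbers. If the eigenspace is a sum of distinct quaternionic representations, the number of conditions can be as small as $m^2/(4|G|)$. If $X/G$ resembles a right-angled polygon with many sides, the number of parameters is about $8g/|G|$. Equating these gives $m^2=32g$.

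No other choice of symmetry improves this count. For a real orthogonal representation $E$ of $G$, let $\Sym_G(E)$ denote the space of symmetric endomorphisms of $E$ commuting with $G$.

\begin{proposition}\label{prop_optimal}
Let $G$ be a group of isometries of a closed orientable hyperbolic surface $X$ of genus $g$, and let $E$ be a real eigenspace of the Laplacian. If $\dim\Sym_G(E)-1\le\dim\Teich(X/G)$, then
\begin{gather*}
(\dim E)^2\le32(g-1)+12|G|.
\end{gather*}
\end{proposition}

\noindent The hypothesis holds whenever $G$-invariant hyperbolic deformations can split $E$ in every $G$-invariant way to first order. This is the equivariant form of Arnold's transversality condition \cite{CdV88}. Our groups have order $o(g)$, and for such groups $4\sqrt2$ is thus the largest constant compatible with transversality.

The difficulty in Theorem \ref{thm_main} is to find a point at which the eigenvalues coincide and nearly all of the parameters act independently. We create the parameters with long strips of right-angled pentagons. A triangularity argument shows that they are independent. We then arrange the coincidence using further pieces of relatively small total area.

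Several ingredients are due to others. The scheme of pinching a surface onto a weighted graph and then removing the error by a topological argument is that of \cite{CC}; see also Burger \cite{Bur}. The use of large representations goes back to \cite{BC}, and appears for graphs in Haiman--Schildkraut--Zhang--Zhao \cite{HSZZ}. The doubling of multiplicities in the quaternionic case is the Kramers degeneracy, as in Dyson \cite{Dys}. Our gluing procedure is the standard one for reflection groups \cite{Dav}, and the finite matrix we study is the response matrix of an electrical network \cite{CM}.

The article is organized as follows. In Section \ref{sec_patterns} we build surfaces from labelled pieces and compare their small eigenvalues with those of a graph. In Section \ref{sec_response} we reduce the problem to a finite matrix. In Section \ref{sec_models} we compute this matrix for two kinds of model pieces, which we assemble in Section \ref{sec_proof} to prove Theorem \ref{thm_main}. Section \ref{sec_optimal} contains the proof of Proposition \ref{prop_optimal}.

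\section{Surfaces and graphs of groups}\label{sec_patterns}

Throughout, $G$ is a finite group with a homomorphism $\sgn\colon G\to\{\pm1\}$, and functions are real-valued. We write $(R_kf)(h)=f(hk)$ for right translation. For a subgroup $K$, we let $\Pi_K$ be the average of $R_k$ over $k\in K$. Its range $\ell^2(G/K)$ carries the norm of $\ell^2(G)$ and the left action of $G$.

\subsection{Patterns}

A \textit{piece} is a compact connected oriented surface $P$ with corners, whose boundary is divided into \textit{mirrors} and \textit{necks}. A mirror is a side joining two corners. A neck is either a boundary circle or a side lying between two mirrors. If $P$ has $k$ corners, we define its \textit{area} as
\begin{gather*}
|P|:=\frac{\pi k}2-2\pi\chi(P),
\end{gather*}
and we require it to be positive.

\begin{definition}
A \textit{pattern} is a finite family of pieces $P_v$, glued along their necks to form a connected oriented surface, together with the following labels.
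\begin{enumerate}[(i)]
\item Each mirror is labelled by an involution in $G$ of sign $-1$. Mirrors meeting at a corner have distinct commuting labels. Mirrors which continue one another across an endpoint of a neck have the same label.
\item A piece of genus $k$ carries $k$ disjoint co-oriented simple closed curves with connected complement, called \textit{handles}. Each is labelled by an element of $\ker\sgn$.
\item Each neck $e$ is directed from a piece $P_{v(e)}$ to a piece $P_{v'(e)}$ and has a label $\gamma_e\in\ker\sgn$. If $e$ is an arc, then $\gamma_e=1$.
\end{enumerate}
We let $G_v$ be the group generated by the labels of the mirrors and handles of $P_v$. The \textit{area} of the pattern is $\mathcal A:=\sum_v|P_v|$.
\end{definition}

Regard each piece as an orbifold with reflecting mirrors and right angles. It has negative Euler characteristic, and the lengths of its necks are part of a system of Fenchel--Nielsen coordinates \cite[Section 13.3]{Thu}. We fix all the other coordinates, including the twists along circular necks. Every vector $w=(w_e)$ of positive lengths then determines a hyperbolic metric on the pattern with geodesic mirrors and necks. It depends continuously on $w$. As $w\to0$, each piece converges to an orbifold of finite area with a cusp in place of each neck.

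Cut the pieces along their handles and take one copy of the result for each $h\in G$. Glue a mirror labelled $s$ in copy $h$ to the same mirror in copy $hs$. Along a handle or neck labelled $\gamma$, glue the initial side in copy $h$ to the terminal side in copy $h\gamma$. By (i), four right angles meet at every corner, so we obtain a closed hyperbolic surface $X(w)$. We orient it by giving copy $h$ the sign $\sgn(h)$. The group $G$ acts on $X(w)$ isometrically by left multiplication. If $X(w)$ is connected, its genus satisfies
\begin{gather}\label{eqn_genus}
4\pi(g-1)=|G|\,\mathcal A.
\end{gather}

\subsection{The limiting graph}

The necks lift to disjoint simple closed geodesics in $X(w)$. The complementary components lying over $P_v$ are indexed by $G/G_v$, and each has area $|G_v|\,|P_v|$. Thus the functions on the dual graph form the space
\begin{gather*}
\cH:=\bigoplus_v\ell^2(G/G_v).
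\end{gather*}
Weighting the edges of this graph by length and its vertices by area gives the quadratic forms
\begin{gather}\label{eqn_forms}
\cE_w(f):=\sum_ew_e\|f_{v(e)}-R_{\gamma_e}f_{v'(e)}\|^2,\qquad \cM(f):=\sum_v|P_v|\,\|f_v\|^2.
\end{gather}
We call the $w_e$ \textit{weights}, and we call the eigenvalues of $\cE_w$ relative to $\cM$ the \textit{graph eigenvalues}.

The next result is an equivariant version of the comparison in \cite{CC,Bur}. We number the eigenvalues of a surface as $0=\lambda_0<\lambda_1\le\cdots$.

\begin{proposition}\label{prop_pinching}
Suppose that $X(w)$ is connected, and let $n=\dim\cH$. As $\varepsilon\to0$, the eigenvalue $\lambda_n$ of $X(\varepsilon w)$ stays bounded away from zero, and there is a $G$-equivariant isomorphism $J$ from $\cH$ onto the span of the first $n$ eigenfunctions such that
\begin{gather*}
\|Jf\|^2=(1+o(1))\cM(f),\qquad \frac\pi\varepsilon\|\nabla Jf\|^2=\cE_w(f)+o(1)\cM(f).
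\end{gather*}
These statements are uniform for $w$ in a compact set of positive vectors.
\end{proposition}

\begin{proof}
The theorem of Schoen--Wolpert--Yau \cite{SWY} gives a constant $c>0$, depending only on $g$, with the following properties. For $k<2g-2$, the eigenvalue $\lambda_k$ is at least $c$ times the least total length of a disjoint system of simple closed geodesics cutting the surface into $k+1$ components. Moreover $\lambda_{2g-2}\ge c$. The geodesics over the necks cut $X(\varepsilon w)$ into only $n$ components, and all other simple closed geodesics have length bounded below. Hence $\lambda_n$ is bounded below.

A geodesic of length $l$ over a neck has a collar with metric $dt^2+l^2\cosh^2t\,d\vartheta^2$, where $\vartheta\in\R/\mathbb Z$ and $|t|\le\log(1/\varepsilon)+O(1)$. These collars are disjoint. For $f\in\cH$, let $\tilde f$ be the corresponding piecewise constant function, replaced by its harmonic interpolation on the part $|t|\le\frac12\log(1/\varepsilon)$ of each collar. This part has area $O(\sqrt\varepsilon)$. Since $\int_\R dt/\cosh t=\pi$, for $\cM(f)=1$ we have
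\begin{gather*}
\|\tilde f\|^2=1+o(1),\qquad\frac\pi\varepsilon\|\nabla\tilde f\|^2=\cE_w(f)+o(1).
\end{gather*}
In particular $\lambda_{n-1}=O(\varepsilon)$, so the span of the first $n$ eigenfunctions is $G$-invariant. Let $Jf$ be the orthogonal projection of $\tilde f$ onto it. Then $\|Jf-\tilde f\|^2=O(\varepsilon)$ and $\|\nabla Jf\|\le\|\nabla\tilde f\|$.

It remains to bound $\|\nabla Jf\|$ from below. The band of width one at either end of a collar has area bounded below, and $\tilde f$ is constant on it. So this band contains a circle $t=\mathrm{const}$ on which the mean of $Jf$ differs from that constant by $O(\sqrt\varepsilon)$. If the means of a function on two circles differ by $d$, then by Cauchy--Schwarz its energy in the collar is at least $ld^2/\pi$. Summing over the collars gives $\frac\pi\varepsilon\|\nabla Jf\|^2\ge\cE_w(f)-o(1)$.
\end{proof}

\section{The response matrix}\label{sec_response}

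Fix a piece $P_o$ of the pattern, which we call the \textit{hub}. Since the pattern is connected, $\cE_w$ is positive definite on $\{f\in\cH:f_o=0\}$.

\begin{definition}
The \textit{response matrix} is the symmetric operator $L(w)$ on $\ell^2(G/G_o)$ given by
\begin{gather*}
\langle L(w)F,F\rangle=\min\{\cE_w(f):f\in\cH,\ f_o=F\}.
\end{gather*}
\end{definition}

It is nonnegative, annihilates constants, commutes with $G$, and is smooth in $w$. It is the sum of the responses of the connected components of the complement of the hub.

Let $A$ be a normal abelian subgroup of $G$. A \textit{type} is an orbit of characters of $A$ under conjugation by $G$ and inversion. Each real orthogonal representation of $G$ is the orthogonal sum of its components of the various types, and equivariant operators preserve these components.

\begin{proposition}\label{prop_criterion}
Consider a pattern of area $\mathcal A$, and a nonempty set $\cT$ of nontrivial types occurring in $\ell^2(G/G_o)$. Let some of the weights vary near a positive vector $w^*$, the others being fixed. Suppose that:
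\begin{enumerate}
\item $L(w)$ acts on the component of type $\tau\in\cT$ by a scalar $\Psi_\tau(w)$, and $\Psi=(\Psi_\tau)_{\tau\in\cT}$ is a submersion at $w^*$;
\item the numbers $\Psi_\tau(w^*)$ have a common value $\Lambda>0$;
\item on the sum of the other components, $0$ is a simple eigenvalue of $L(w^*)$ and every other eigenvalue exceeds $\Lambda$.
\end{enumerate}
Then there is a closed connected orientable hyperbolic surface of area $|G|(\mathcal A+4\pi)$, with an isometric action of $G$, whose $\lambda_1$-eigenspace has a nonzero component of every type in $\cT$.
\end{proposition}

\begin{proof}
Let $p^*=(\Lambda,\dots,\Lambda)\in\R^\cT$. Choose a closed ball $\mathbb B$ of radius $\kappa$ around $p^*$ and a continuous map $p\mapsto w(p)$ on $\mathbb B$ with $w(p^*)=w^*$ and $\Psi(w(p))=p$. Shrinking $\kappa$, we may assume that (3) holds at every $w(p)$ with $\Lambda+2\kappa$ in place of $\Lambda$. All estimates below are uniform in $p\in\mathbb B$.

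We first arrange that the bottom of the graph spectrum is governed by $L$. Add a circular neck to the hub, and attach to it a one-holed torus with trivial labels and weight $\delta$. The torus has area $2\pi$, and the total area increases by $4\pi$. The resulting surface is connected, because the kernel of $L$ consists of the constants.

For small $\delta$ and $0\le\mu<\delta/(2\pi)$, the form $\cE-\mu\cM$ of the enlarged pattern is positive definite on $\{f_o=0\}$. We minimize it with $f_o=F$ fixed. The torus contributes
\begin{gather*}
\min_{F'\in\ell^2(G)}\big(\delta\|F'-F\|^2-2\pi\mu\|F'\|^2\big)=-\nu(\mu)\|F\|^2,\qquad\nu(\mu):=\frac{2\pi\mu\delta}{\delta-2\pi\mu},
\end{gather*}
and the remaining terms contribute $\langle L(w(p))F,F\rangle+O(\delta)\|F\|^2$. Hence the number of graph eigenvalues of a given type below $\mu$ equals the number of negative eigenvalues of that type of an operator
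\begin{gather*}
L(w(p))-\nu(\mu)I+O(\delta).
\end{gather*}
The function $\nu$ is an increasing bijection from $[0,\delta/(2\pi))$ to $[0,\infty)$. It follows that, type by type, the graph eigenvalues $\mu_j$ below $\delta/(2\pi)$ correspond in order to the eigenvalues $\Lambda_j$ of $L(w(p))$, with
\begin{gather}\label{eqn_nu}
\nu(\mu_j)=\Lambda_j+O(\delta).
\end{gather}
Fix $\delta$ so that this error is at most $\kappa/(2|\cT|)$.

Now multiply all weights by $\varepsilon$ and form the surface. Let $\lambda_\tau(p)$ be its lowest eigenvalue of type $\tau$, which is continuous in $p$. By Proposition \ref{prop_pinching} and the min-max principle, the first $\dim\cH$ eigenvalues, multiplied by $\pi/\varepsilon$, converge type by type to the graph eigenvalues. The others, multiplied by $\pi/\varepsilon$, tend to infinity. By \eqref{eqn_nu}, for small $\varepsilon$ the continuous map
\begin{gather*}
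\Phi(p):=\big(\nu(\pi\lambda_\tau(p)/\varepsilon)\big)_{\tau\in\cT}
\end{gather*}
is defined on $\mathbb B$ and satisfies $|\Phi(p)-p|\le\kappa$. Moreover, every positive eigenvalue of a type outside $\cT$ exceeds $\lambda^*:=\varepsilon\nu^{-1}(\Lambda)/\pi$.

By Brouwer's theorem, the map $p\mapsto p^*+p-\Phi(p)$ has a fixed point in $\mathbb B$. At this point $\lambda_\tau(p)=\lambda^*$ for all $\tau\in\cT$, and $\lambda^*$ is the first positive eigenvalue.
\end{proof}

\section{Response of the model pieces}\label{sec_models}

\subsection{The group}

Let $q\geq2$ be a power of $2$, and write $\bar\sigma=\sigma^q$ for $\sigma\in\F_{q^2}$. The Sylow $2$-subgroup of $\mathrm{SU}_3(q)$ is
\begin{gather*}
Q=\{(\sigma,\zeta)\in\F_{q^2}^2:\zeta+\bar\zeta=\sigma\bar\sigma\},\qquad(\sigma,\zeta)(\sigma',\zeta')=(\sigma+\sigma',\zeta+\zeta'+\sigma\bar\sigma').
\end{gather*}
It has order $q^3$, and $Z:=\{0\}\times\F_q$ is a central subgroup of exponent $2$.

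Let $U$ be a vector space over $\F_3$ with $r$ elements, and put $V=U\times U$. Let $a$ and $b$ be the automorphisms of $V\times Q$ which negate the first and the second copy of $U$, respectively. We define
\begin{gather*}
\Gamma:=V\times Q,\qquad D:=\{1,a,b,ab\},\qquad G:=\Gamma\rtimes D,\qquad A:=V\times Z.
\end{gather*}
Then $|G|=4r^2q^3$. We let $\sgn$ be trivial on $\Gamma$ and equal to $-1$ on $a$ and $b$. For $x,y\in U$, the elements
\begin{gather*}
a_x:=(x,0)\,a,\qquad b_y:=(0,y)\,b
\end{gather*}
are distinct commuting involutions of sign $-1$.

The subgroup $A$ is central in $\Gamma$, and $ab$ acts on it by inversion. So types are $D$-orbits of characters. We write a character of $A$ as $\chi=(\xi,\beta)$, with $\xi\in\widehat V$ and $\beta\in\widehat Z$.

\begin{lemma}\label{lem_quaternionic}
Let $\tau$ be the type of a character $(\xi,\beta)$ with $\beta\ne1$. Every nonzero real representation of $G$ of type $\tau$ has dimension at least $2q|\tau|$.
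\end{lemma}

\begin{proof}
The commutator of $(\sigma,\zeta)$ and $(\sigma',\zeta')$ is $(0,\sigma\bar\sigma'+\bar\sigma\sigma')$. For fixed $\sigma\ne0$ it takes every value in $Z$. Hence an irreducible character $\psi$ of $Q$ lying over $\beta$ vanishes outside $Z$, and orthogonality gives $\psi=q\beta$ on $Z$. We have $(\sigma,\zeta)^2=(0,\sigma\bar\sigma)$, and each nonzero element of $\F_q$ equals $\sigma\bar\sigma$ for $q+1$ values of $\sigma$. The Frobenius--Schur indicator of $\psi$ is therefore
\begin{gather*}
\frac1{q^3}\sum_{\eta\in Q}\psi(\eta^2)=\frac1q\sum_{\sigma\in\F_{q^2}}\beta(\sigma\bar\sigma)=\frac{1-(q+1)}q=-1.
\end{gather*}
So a nonzero real representation of $Q$ on which $Z$ acts by $\beta$ has dimension at least $2q$.

Now complexify a real representation of $G$ of type $\tau$. It splits into $|\tau|$ weight spaces for $A$ of equal dimension. Complex conjugation composed with $ab$ is an antilinear involution of each weight space which commutes with $Q$. Thus each weight space is the complexification of a real representation of $Q$, and has dimension at least $2q$.
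\end{proof}

From now on the hub has group $G_o=D$. We identify $\ell^2(G/D)$ with the functions on $\Gamma$ by restriction. For a function $c$ on $\Gamma\setminus\{1\}$, let
\begin{gather*}
L_c:=\frac14\sum_{d\in D}\sum_{\gamma\ne1}c(\gamma)(I-R_{d\gamma d}).
\end{gather*}
For $h\in G$, define $\bar h\in\Gamma$ by $h\in\bar hD$. On $\ell^2(G/D)$ we have
\begin{gather}\label{eqn_average}
\Pi_DR_h=\frac14\sum_{d\in D}R_{d\bar hd},
\end{gather}
where the right-hand side acts on functions on $\Gamma$.

\subsection{Connectors}

Let $W$ be a subspace of $V$, and let $B=W\gamma_1\sqcup\dots\sqcup W\gamma_k$ be a union of cosets in $\Gamma$. The corresponding \textit{connector} is a piece of genus $\max(1,\dim W)$ with no mirrors and $k$ circular necks. Its handles are labelled by a basis of $W$, or by $1$ if $W=0$. Its necks are directed towards the hub, are labelled $\gamma_1,\dots,\gamma_k$, and have a common weight $w$. Counting the $k$ holes made in the hub, attaching it adds area
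\begin{gather}\label{eqn_connector_area}
4\pi(\max(1,\dim W)+k-1).
\end{gather}

\begin{lemma}\label{lem_connector}
The response of a connector is $L_c$, where
\begin{gather*}
c(\gamma)=\frac{wk}{|B|^2}\,\#\{(\gamma',\gamma'')\in B^2:(\gamma')^{-1}\gamma''=\gamma\}.
\end{gather*}
\end{lemma}

\begin{proof}
We minimize $w\sum_i\|f-R_{\gamma_i}F\|^2$ over $f\in\ell^2(G/W)$. The minimizer is $f=|B|^{-1}\sum_{\gamma\in B}R_\gamma F$, and the minimum is $wk(\|F\|^2-\|f\|^2)$. Expand $\|f\|^2$ and apply \eqref{eqn_average}.
\end{proof}

The \textit{link} for an element $\gamma\ne1$ is the connector with $W=0$ and $B=\{1,\gamma\}$. It adds area $8\pi$, and has $c=\frac w2(\mathbf 1_{\{\gamma\}}+\mathbf 1_{\{\gamma^{-1}\}})$.

\subsection{Strips}

Fix $\ell\ge2$, and put $n=2\ell+1$. A \textit{strip} is specified by elements $x_1,\dots,x_{\ell+1},y_1,\dots,y_\ell\in U$ and $z\in Z\setminus\{1\}$. Set
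\begin{gather*}
(s_0,s_1,\dots,s_n):=(b,a_{x_1},b_{y_1},a_{x_2},b_{y_2},\dots,b_{y_\ell},a_{x_{\ell+1}}).
\end{gather*}
The strip consists of pentagons $P_1,\dots,P_n$. The sides of $P_j$ are, in cyclic order,
\begin{gather*}
e_j,\quad\text{a mirror }s_{j-1},\quad\text{a mirror }s_j,\quad e_{j+1},\quad\text{a mirror }a.
\end{gather*}
Here $e_1,\dots,e_n$ are necks, of weights $w_1,\dots,w_n$, and $e_{n+1}$ is a mirror labelled $b_{y_\ell}$. We give $P_1$ one handle, labelled $z$. Thus the group of $P_j$ is $K_j=\langle a,s_{j-1},s_j\rangle$ for $j\ge2$, while $K_1=\langle a,s_0,s_1,z\rangle$.

The neck $e_1$ is glued to the hub. For this purpose the hub is a polygon with three consecutive sides for each strip: a mirror $a$, a neck, and a mirror $b$. It also has a hole for each neck of a connector. A strip contributes $n\pi/2+4\pi$ through its own pieces and $3\pi/2$ through the hub, so it adds area
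\begin{gather}\label{eqn_strip_area}
(\ell+6)\pi.
\end{gather}

A \textit{class} is a $D$-orbit $[u,u',z']=\{(\pm u,\pm u',z')\}$ in $A\setminus\{1\}$. Let $\mathcal C$ be the space of functions on $A\setminus\{1\}$ which are constant on classes. For $2\le j\le n$, put
\begin{gather*}
A_j:=\langle x_1,\dots,x_{\lceil j/2\rceil}\rangle\times\langle y_1,\dots,y_{\lfloor j/2\rfloor}\rangle\times\langle z\rangle,
\end{gather*}
and call $[x_{\lceil j/2\rceil},y_{\lfloor j/2\rfloor},z]$ the $j$th \textit{leading class} of the strip.

\begin{lemma}\label{lem_strip}
The response of a strip is $L_c$ for a function $c\in\mathcal C$ depending smoothly on the weights. Moreover:
\begin{enumerate}
\item If $z$ is replaced by $\phi(z)$ for an automorphism $\phi$ of $Z$, then $c(v,z')$ is replaced by $c(v,\phi^{-1}(z'))$.
\item Let $2\le j\le n$. As $\theta\to0^+$, the function $(\partial_{w_1}+\dots+\partial_{w_j})c$, evaluated at $w_i=\theta^i$, converges. Its limit is supported in $A_j$ and is positive on the $j$th leading class.
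\end{enumerate}
\end{lemma}

\begin{proof}
We minimize $\sum_iw_i\|f_i-f_{i-1}\|^2$ over $f_i\in\ell^2(G/K_i)$, with $f_0=F$. All $K_i$ lie in $A\rtimes D$, so the problem splits into identical problems on the left cosets of this subgroup. On one such coset, the response is an operator on functions on $A$ which commutes with $A\rtimes D$ and annihilates constants. Hence it is $L_c$ for a unique $c\in\mathcal C$. An automorphism of $Z$ extends to $A\rtimes D$, fixing $V$ and $D$. This proves (1).

For (2), write $\Pi_i=\Pi_{K_i}$. When $w_i=\theta^i$, the minimizer is determined by
\begin{gather*}
(1+\theta)f_i=\Pi_i(f_{i-1}+\theta f_{i+1})\quad(1\leq i<n),\qquad f_n=\Pi_nf_{n-1}.
\end{gather*}
At $\theta=0$ this linear system is triangular and invertible. So $f_i\to\Pi_i\cdots\Pi_1F$ as $\theta\to0$. The derivative of the minimum with respect to $w_i$ is $\|f_i-f_{i-1}\|^2$. By Pythagoras, the sum of the first $j$ derivatives tends to
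\begin{gather*}
\|F\|^2-\|\Pi_j\cdots\Pi_1F\|^2=\langle(I-\Pi_1\cdots\Pi_{j-1}\Pi_j\Pi_{j-1}\cdots\Pi_1)F,F\rangle.
\end{gather*}
By \eqref{eqn_average}, the limit in (2) is the $D$-average of the law of $\bar h$, restricted to $A\setminus\{1\}$. Here
\begin{gather*}
h=k_1\cdots k_{j-1}k_jk'_{j-1}\cdots k'_1,
\end{gather*}
with $k_i,k_i'$ independent and uniform in $K_i$. Since $K_1,\dots,K_j\subset A_j\rtimes D$, this law is supported in $A_j$. Taking $k_1=z$, $k_j=s_{j-1}s_j$ and all other factors trivial gives $\bar h=(x_{\lceil j/2\rceil},y_{\lfloor j/2\rfloor},z)$.
\end{proof}

\section{Construction of the surfaces}\label{sec_proof}

We now prove Theorem \ref{thm_main} by building a pattern which satisfies the three hypotheses of Proposition \ref{prop_criterion}. Fix $\ell$ and $q$, and set
\begin{gather*}
M:=\prod_{j=1}^\ell(3^j-1),\qquad\mathcal R:=\F_3[T]/(T^M-1),\qquad U:=\mathcal R^{3N}.
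\end{gather*}
Then $|V|=r^2=\rho^3$, where $\rho:=3^{2MN}$. Asymptotic notation refers to $N\to\infty$ with $\ell$ and $q$ fixed.

\subsection{Independent parameters}

Let $U_0\subset U$ be the union of the following subspaces:
\begin{enumerate}[(i)]
\item $p(T)U$, for each polynomial $p$ of degree at most $\ell$ with at least two nonzero coefficients;
\item the kernels of $T^i+1$ and $T^i-1$, for $0<i<M$.
\end{enumerate}
A polynomial as in (i) has a monic irreducible factor other than $T$, of some degree $j\le\ell$. This factor divides $T^{3^j-1}-1$, and hence $T^M-1$. So $p\mathcal R$ is a proper ideal. The elements $T^i\pm1$ in (ii) are nonzero in $\mathcal R$, so their annihilators are proper ideals too. Each listed subspace therefore has at most $3^{-3N}r$ elements, and $|U_0|=o(r)$.

The group $\{\pm T^i\}$, of order $2M$, acts freely on $U\setminus U_0$. Let $\mathcal X$ be a set of orbit representatives. The sets
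\begin{gather*}
S(i,i'):=\{(i+k,i'+k),\ (i+k+1,i'+k):0\le k<\ell\},
\end{gather*}
with $\ell\mid i'$ and $i-i'$ even, partition $\mathbb Z^2$. We keep those contained in $\{0,\dots,M-1\}^2$; they cover at least $M^2-4\ell M$ points. For each retained $S(i,i')$, each $x,y\in\mathcal X$ and each $z\in Z\setminus\{1\}$, we attach the strip with data $z$ and
\begin{gather*}
x_k=T^{i+k-1}x,\qquad y_k=T^{i'+k-1}y.
\end{gather*}
Its leading classes are the $[T^kx,T^{k'}y,z]$ with $(k,k')\in S(i,i')$. We call such a class \textit{active}, and we call $k+k'$ its \textit{height}. Each active class occurs as a leading class exactly once. All other classes are called \textit{passive}. For each passive class we attach the link for one of its elements.

There are $q(r+1)^2/4-1$ classes. The number of active ones is at most $qr^2/4$ and at least $(q-1)(1-4\ell/M)(r-|U_0|)^2/4$. Hence
\begin{gather}\label{eqn_counts}
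\#\{\text{strips}\}\le\frac{qr^2}{8\ell},\qquad\#\{\text{links}\}\le\frac{qr^2}4\Big(\frac1q+\frac{4\ell}M+o(1)\Big).
\end{gather}
Let $w$ be the vector of weights of these strips and links, and let $L_{c(w)}$, with $c(w)\in\mathcal C$, be their total response.

\begin{lemma}\label{lem_submersion}
There is $\theta>0$ such that $w\mapsto c(w)$ is a submersion at every $w$ for which each strip has weights $\theta,\theta^2,\dots,\theta^n$.
\end{lemma}

\begin{proof}
The derivative of $c$ with respect to the weight of a link is a positive multiple of the indicator function of its passive class. It therefore suffices to show that the functions $(\partial_{w_1}+\dots+\partial_{w_j})c$, for all strips and $2\le j\le n$, restrict to a basis of the functions on active classes. Their restrictions form a square matrix which does not depend on the weights of the links. We show that its limit as $\theta\to0$ is invertible.

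Consider an element of the subgroup $A_j$ of one strip which lies in an active class. Its first coordinate is $p(T)T^ix$, where $\deg p<\lceil j/2\rceil\le\ell+1$. This coordinate is not in $U_0$, so $p$ has exactly one nonzero coefficient. The first coordinate is therefore $\pm x_k$ with $k\le\lceil j/2\rceil$. Likewise the second is $\pm y_{k'}$ with $k'\le\lfloor j/2\rfloor$, and the third is $z$. So the class is either the $j$th leading class or has strictly smaller height. By Lemma \ref{lem_strip}(2), ordering the active classes by height makes the limit matrix triangular with positive diagonal.
\end{proof}

\subsection{Equal eigenvalues}

Since $A$ is central in $\Gamma$, the operator $L_c$ with $c\in\mathcal C$ acts on the type of $\chi$ by the scalar
\begin{gather*}
\hat c(\chi):=\sum_{\alpha\in A\setminus\{1\}}c(\alpha)(1-\chi(\alpha)).
\end{gather*}
By Fourier inversion, $c\mapsto\hat c$ is an isomorphism from $\mathcal C$ onto the real functions on nontrivial types.

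\begin{lemma}\label{lem_balance}
There is a positive vector $w^*$ at which $w\mapsto c(w)$ is a submersion, and for which $\widehat{c(w^*)}$ takes the same value $\Lambda_0$ at all $(\xi,\beta)$ with $\xi\ne1$ and $\beta\ne1$.
\end{lemma}

\begin{proof}
Give the strips the weights in Lemma \ref{lem_submersion}, and give weight $1$ to the link of each passive class $[u,u',z]$ with $z\ne1$. This collection is invariant under the automorphisms of $Z$, which act transitively on $Z\setminus\{1\}$. By Lemma \ref{lem_strip}(1), there is a function $\varphi$ on $V$ with $c(v,z)=\varphi(v)$ for all $z\ne1$.

The remaining links correspond to the classes $[u,u',1]$, all of which are passive. Given a sufficiently large constant $C$, we can choose positive weights for them so that $c(v,1)=\varphi(v)+C$ for all $v\ne0$. If $\xi\ne1$ and $\beta\ne1$, then
\begin{align*}
\hat c(\xi,\beta)&=\sum_{v\in V}\sum_{z\in Z}\varphi(v)(1-\xi(v)\beta(z))+C\sum_{v\in V}(1-\xi(v))\\
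&=q\sum_{v\in V}\varphi(v)+Cr^2.\qedhere
\end{align*}
\end{proof}

\subsection{Raising the other eigenvalues}

The value $\Lambda_0$ need not be the lowest positive eigenvalue of the response. We correct this with connectors modelled on a regular spread of lines in three-space.

Choose an additive isomorphism $V\cong\F_{\rho^2}\times\F_\rho$, and let $V'=\F_{\rho^2}\times\{0\}$. Let $\cT$ be the set of types of those $(\xi,\beta)$ for which $\beta\ne1$ and $\xi$ is nontrivial on $dV'd$ for every $d\in D$. Since $V'$ has index $\rho$ in $V$,
\begin{gather}\label{eqn_types}
\sum_{\tau\in\cT}|\tau|\ge(q-1)(r^2-4\rho).
\end{gather}

\begin{lemma}\label{lem_background}
For large $N$, there is a family of connectors which adds area $o(r^2)$ and whose response $L'$ has the following property. It acts by one scalar $\Lambda'>0$ on all types in $\cT$, and $L'\ge\Lambda'+1$ on the functions of mean zero in all other types.
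\end{lemma}

\begin{proof}
For large $N$ we have $\rho\ge q^3$. We can then choose elements $\omega_\eta\in\F_{\rho^2}$, for $\eta\in Q$, in distinct additive cosets of $\F_\rho$. For $p\in\F_{\rho^2}$, let
\begin{gather*}
B_p:=\{((t+\omega_\eta)p,\,t,\,\eta):t\in\F_\rho,\ \eta\in Q\}\subset\F_{\rho^2}\times\F_\rho\times Q=\Gamma.
\end{gather*}
This is a union of $q^3$ cosets of $W_p:=\{(tp,t):t\in\F_\rho\}$. Let $c_p$ be the function in Lemma \ref{lem_connector} for this connector with weight $\rho$. Thus $|B_p|\,c_p(\gamma)$ counts the solutions $(t,\eta,t',\eta')$ of
\begin{gather*}
\gamma=((t'-t+\omega_{\eta'}-\omega_\eta)p,\ t'-t,\ \eta^{-1}\eta').
\end{gather*}
Given $(t,\eta)$, the last two coordinates determine $(t',\eta')$. If $\gamma\notin V'$, the coefficient of $p$ is then nonzero, so exactly one $p$ solves the equation. If $\gamma\in V'\setminus\{1\}$, there is no solution. Hence $\sum_pc_p=\mathbf 1_{\Gamma\setminus V'}$ on $\Gamma\setminus\{1\}$.

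The set $B_0$ is a subgroup containing $Z$, and $c_0=\mathbf 1_{B_0}$. We attach the connectors $B_p$ with $p\ne0$, together with a link of weight $1$ for each element of $B_0\setminus Z$. By \eqref{eqn_connector_area}, these add area $O(\rho^2\log\rho)=o(r^2)$. Their response is $L_c$ with $c=\mathbf 1_{\Gamma\setminus(V'\cup Z)}$. As an operator on functions on $\Gamma$, this is
\begin{gather*}
L'=|\Gamma|(I-\Pi_\Gamma)-\frac{\rho^2}4\sum_{d\in D}(I-\Pi_{dV'd})-q(I-\Pi_Z).
\end{gather*}
On the types in $\cT$ all these projections vanish, so $L'$ acts by $\Lambda'=|\Gamma|-\rho^2-q$. On any other type, $\Pi_Z$ or one of the $\Pi_{dV'd}$ acts as the identity on each weight space of $A$. On functions of mean zero this gives $L'\ge\Lambda'+\min(q,\rho^2/4)$.
\end{proof}

\subsection{Genus and multiplicity}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Attach to the hub the strips and links counted in \eqref{eqn_counts}. Attach also the connectors of Lemma \ref{lem_background}, with their weights multiplied by a fixed $C'>\Lambda_0$. The response of the resulting pattern is
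\begin{gather*}
L(w)=L_{c(w)}+C'L'.
\end{gather*}
On a type $\tau\in\cT$ it acts by $\widehat{c(w)}(\tau)+C'\Lambda'$. By Lemma \ref{lem_balance}, hypotheses (1) and (2) of Proposition \ref{prop_criterion} hold at $w^*$, with $\Lambda=\Lambda_0+C'\Lambda'$. Since $L_{c(w^*)}\ge0$, we have $L(w^*)\ge C'(\Lambda'+1)>\Lambda$ on the functions of mean zero in the other types. So hypothesis (3) holds as well.

Let $X$ be the surface given by Proposition \ref{prop_criterion}. By Lemma \ref{lem_quaternionic} and \eqref{eqn_types},
\begin{gather*}
m_1(X)\ge2q(q-1)(1-o(1))\,r^2.
\end{gather*}
By \eqref{eqn_strip_area}, \eqref{eqn_counts} and Lemma \ref{lem_background}, the area of the pattern satisfies
\begin{gather*}
\mathcal A+4\pi\le\frac{\pi qr^2}8\Big(1+\frac6\ell+\frac{16}q+\frac{64\ell}M+o(1)\Big).
\end{gather*}
Since $|G|=4r^2q^3$, the genus of $X$ satisfies
\begin{gather*}
|G|\le g-1=\frac{|G|(\mathcal A+4\pi)}{4\pi}\le\frac{q^4r^4}8\Big(1+\frac6\ell+\frac{16}q+\frac{64\ell}M+o(1)\Big).
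\end{gather*}
Letting $N\to\infty$, we obtain
\begin{gather*}
\limsup_{g\to\infty}\frac{m(g)^2}g\ge\frac{32\,(1-1/q)^2}{1+6/\ell+16/q+64\ell/M}.
\end{gather*}
As $M\ge3^\ell-1$, the right-hand side tends to $32$ when $\ell,q\to\infty$.
\end{proof}

\section{The limits of parameter counting}\label{sec_optimal}

\begin{proof}[Proof of Proposition \ref{prop_optimal}]
Write $E=\bigoplus_\sigma\sigma^{\oplus k_\sigma}$, where $\sigma$ runs over the real irreducible representations of $G$. Let $e_\sigma\in\{1,2,4\}$ be the dimension of $\mathrm{End}_G(\sigma)$. Then
\begin{gather*}
\dim\Sym_G(E)=\sum_\sigma\Big(k_\sigma+e_\sigma\binom{k_\sigma}2\Big)\ge\frac14\sum_\sigma e_\sigma k_\sigma^2,\qquad|G|=\sum_\sigma\frac{(\dim\sigma)^2}{e_\sigma}.
\end{gather*}
By Cauchy--Schwarz, $(\dim E)^2\le4|G|\dim\Sym_G(E)$.

Suppose that the orbifold $X/G$ has $n_1$ cone points and $n_2$ corner reflectors, and that its underlying surface has Euler characteristic $\chi_0\le2$. By \cite[Section 13.3]{Thu},
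\begin{gather*}
\dim\Teich(X/G)=-3\chi_0+2n_1+n_2,\qquad\frac{2g-2}{|G|}\ge-\chi_0+\frac{n_1}2+\frac{n_2}4.
\end{gather*}
Hence $\dim\Teich(X/G)\le8(g-1)/|G|+2$. The hypothesis now gives $\dim\Sym_G(E)\le8(g-1)/|G|+3$, and the result follows.
\end{proof}

Proposition \ref{prop_optimal} says nothing about eigenvalues which coincide although there are more conditions than parameters, so it is not an upper bound for $m(g)$. Our construction also produces only special genera. This leaves the following questions.

\begin{question}
Is $m(g)=O(\sqrt g)$? Does $m(g)$ exceed the right-hand side of \eqref{eqn_conjecture} for every sufficiently large $g$?
\end{question}

\end{document}
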